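\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exmp}[thm]{Example}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\HH}{\mathbb H}
\newcommand{\U}{\mathcal U}
\newcommand{\OO}{\mathcal O}
\newcommand{\D}{\mathcal D}
\newcommand{\fa}{\mathfrak a}
\newcommand{\Pd}{\mathbf P^\bullet}
\newcommand{\Qd}{\mathbf Q^\bullet}
\newcommand{\pH}{{}^p\!H^0}
\newcommand{\Slc}{\Sigma_{\mathrm{lc}}}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dv}{div}

\title{Vanishing Cycles and Log Canonical Modifications}
\author{Claude}
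\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that an algebraic family of normal Gorenstein singularities with no vanishing cycles has a simultaneous log canonical modification. The dimension is arbitrary, and the singularities need be neither isolated nor complete intersections. The reason is that the centre of every exceptional divisor of the log canonical modification has a complex link with non-zero top Betti number.
\end{abstract}

\maketitle

\section*{\S0. Introduction}

L\^e and Saito [L-S] proved that a family of isolated hypersurface singularities with constant Milnor number satisfies Thom's $a_f$ condition. In [M], Massey carried this result over to arbitrary singular spaces. For a function $t$ on a space $X$, he defined the \emph{$\C$-critical locus} $\Sigma_\C t$ as the set of points at which the Milnor fibre of $t$ is not $\C$-acyclic, and he argued that this is the place where the fibres of $t$ really change.

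Thom's condition is a statement about limits of tangent spaces. An older and more demanding test of equisingularity asks whether the singularities of the fibres can be improved simultaneously, by one birational map. Do the vanishing cycles control the birational geometry of the fibres?

Above dimension two there is no preferred resolution, but there is a preferred partial resolution. Let $X$ be a normal complex algebraic variety and let $B$ be a reduced divisor, possibly zero, such that $K_X+B$ is $\Q$-Cartier. By Odaka and Xu [O-X], there is a unique projective birational morphism $\pi:X'\to X$ from a normal variety with the following property: if $\Delta$ is the sum of the strict transform of $B$ and all of the exceptional prime divisors, then $(X',\Delta)$ is log canonical and $K_{X'}+\Delta$ is $\pi$-ample. This is the \emph{log canonical modification} of $(X,B)$. It leads to one more notion of critical point.

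\begin{defn}
Let $t$ be a non-constant regular function on $X$. The \emph{log canonical critical locus} $\Slc t$ is the set of $x\in X$ such that the pair
$$\big(X',\ \Delta+\dv(t\circ\pi-t(x))\big)$$
fails to be log canonical at some point of $\pi^{-1}(x)$.
\end{defn}

Our main result combines Theorem 4.3 with Propositions 1.4 and 1.5.

\begin{thm}
Suppose that $K_X+B$ is Cartier. Then
$$\Slc t\ \subseteq\ \overline{\Sigma_\C t}\ \cup\ \overline{\Sigma_\C(t_{|_B})}.$$
Suppose that $x$ lies outside the right-hand side, and that the fibre of $t$ through $x$ is normal. Then, over a neighborhood of $x$, the map $\pi$ induces the log canonical modification of every fibre of $t$. Moreover, for all $m\geqslant2$, the formation of $\pi_*\OO_{X'}(m(K_{X'}+\Delta))$ commutes with restriction to these fibres.
\end{thm}

In Section 5, we obtain a simultaneous log canonical modification for each of the following kinds of algebraic families:
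\begin{itemize}
\item $\mu$-constant families of isolated complete intersection singularities of dimension at least two;
\item families of functions, on a normal Gorenstein variety, which satisfy the hypotheses of the main theorem of [M];
\item topologically trivial families of hypersurfaces with arbitrary singularities, and of normal $\Q$-Gorenstein singularities (in the last case, the trivialization must respect the singular locus).
\end{itemize}
For isolated singularities, it follows that the volume of Boucksom, de Fernex, and Favre [BFF] is conserved in such families. In the Gorenstein case, so is every log plurigenus $\lambda_m$ with $m\geqslant 2$.

Theorem 0.2 rests on a statement about a single space, which is part of Corollary 3.3. In the language of [M], it says that certain strata are \emph{visible}.

\begin{thm}
Let $X$ be a normal $n$-dimensional variety with $K_X$ Cartier. Let $Z\subseteq X$ be the image of an exceptional prime divisor of the canonical, or of the log canonical, modification of $X$. If $\mathbb L$ is the complex link of $X$ at a general point of $Z$, taken in a normal slice to $Z$, then $\widetilde H^{\,n-\dim Z-1}(\mathbb L;\C)\neq0$.
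\end{thm}

Simultaneous modifications have been studied by many authors. Laufer [La] and Okuma [Ok], for Gorenstein surfaces, and Koll\'ar [K2, Chapter 5], in general, produce them from the constancy of birational invariants such as canonical self-intersection numbers. Here that constancy is a conclusion. Ishii [I] and Leyton-\'Alvarez, Mourtada, and Spivakovsky [LMS] treat hypersurfaces which are governed by a Newton polyhedron, and Aldasoro Rosales [AR] constrains the semistable models of $\mu$-constant families of surfaces. The closest result is in OpenAI's solution of the $\mu$-constant problem [Op], where a central step is the constancy of Wahl's invariant $-P\cdot P$ [W1] in $\mu$-constant families of surfaces in $\C^3$. That proof compares Euler characteristics by means of the Bogomolov--Miyaoka--Yau inequality for surfaces. Ours uses no such inequality, and it has no restriction on the dimension.

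Three ideas enter the proof.

First, a top-degree form on $X$, no matter how bad its poles on a resolution may be, is a section of a $\D$-module whose characteristic variety is determined by the complex links. This $\D$-module corresponds to the top perverse cohomology of the constant sheaf, one of the sheaves which Massey singled out.

Second, the Hodge filtration on such a module begins with the forms which have logarithmic poles, and this is too restrictive for us. We twist it by a negative divisor, so that a form with higher poles lies in its first step. The twist is supported on the boundary, and therefore changes the filtration without changing the $\D$-module. Twisting logarithmic complexes in this way is a technique of Esnault and Viehweg [E-V]. The use of the resulting Koszul complex to detect zeroes of one-forms is modeled on the work of Green and Lazarsfeld [G-L] and of Popa and Schnell [P-S].

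Third, extracting a root of $t$ makes the discrepancies over the special fibre worse, as is familiar from stable reduction, but it has no effect on the vanishing cycles. This turns a theorem about one space into a theorem about families.

Section 1 explains what the absence of log canonical critical points means for the fibres. Section 2 contains the main technical result, Theorem 2.5. In Section 3, we restate that result in terms of valuations and identify the visible strata that it provides. Section 4 treats families, and Section 5 contains the applications.

\section*{Section 1. THE LOG CANONICAL CRITICAL LOCUS}
\setcounter{section}{1}\setcounter{thm}{0}

Throughout, $X$ is a reduced complex algebraic variety of pure dimension $n$, and $B\subseteq X$ is a nowhere dense closed subset. The function $t$ is regular and is non-constant on every component of $X$, and $X_a$ is the scheme $V(t-a)$. Forms and ideals are always non-zero on every component. All of our statements are local, so we may take $X$ to be closed in $\U:=\C^N$, with coordinates $z_1,\dots,z_N$. We write $\tilde t$ for a polynomial which extends $t$.

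\begin{defn}
A \emph{divisor over $X$} is a prime divisor $E$ on a normal variety which is projective and birational over a component of $X$. We write $v_E$ for the order of vanishing along $E$, and $c(E)\subseteq X$ for the image of $E$, its \emph{centre}. If $\omega$ is a rational $n$-form on $X$, we let
$$a_\omega(E):=1+\operatorname{ord}_E\omega .$$
\end{defn}

If $X$ is normal, $B$ is a divisor, and $\omega$ generates $\OO_X(K_X+B)$, then $a_\omega(E)$ is the log discrepancy $a(E;X,B)$. We shall use two standard facts; see [K-M, 2.31 and 5.20].

\begin{itemize}
\item[(a)] Let $\fa_i$ be ideals and $\lambda_i$ be rational numbers. The inequality $a_\omega(E)+\sum\lambda_iv_E(\fa_i)\geqslant0$ holds for all divisors over $X$ as soon as it holds for the prime divisors on one log resolution of $\omega$ and the $\fa_i$.
\item[(b)] Let $p:\widetilde X\to X$ be finite and surjective, with $\widetilde X$ of pure dimension $n$. If $\widetilde E$ is a divisor over $\widetilde X$, then $v_{\widetilde E}$ restricts to $e\,v_E$ for a divisor $E$ over $X$ and an integer $e\geqslant 1$, and $a_{p^*\omega}(\widetilde E)=e\,a_\omega(E)$. Every $E$ arises in this way.
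\end{itemize}

\begin{defn}
Let $j:X-B\to X$ be the inclusion, and let
$$\Pd:=\pH\big(j_!\C^\bullet_{X-B}[n]\big).$$
As in [M], $\Sigma_{\Pd}t$ is the set of $x$ at which $\phi_{t-t(x)}\Pd$ has a non-zero stalk.
\end{defn}

By [M, Theorem 3.2] and its proof,
\begin{equation}
\overline{\Sigma_{\Pd}t}=\big\{x\in X\ \big|\ (x,d_x\tilde t)\in|\Ch(\Pd)|\big\},\qquad X_0\cap\overline{\Sigma_{\Pd}t}=\supp\phi_t\Pd,\tag{$*$}
\end{equation}
where $|\Ch(\Pd)|\subseteq T^*\U$ is the characteristic variety. In particular, $\overline{\Sigma_{\Pd}t}$ is Zariski closed. The functor $\phi_t[-1]$ commutes with $\pH$. Hence the exact sequence $0\to j_!\C_{X-B}\to\C_X\to\C_B\to0$ gives
\begin{equation}
\overline{\Sigma_{\Pd}t}\ \subseteq\ \overline{\Sigma_\C t}\ \cup\ \overline{\Sigma_\C(t_{|_B})}.\tag{$**$}
\end{equation}

\medskip
\textbf{In the rest of this section, $X$ is normal, $B$ is a reduced divisor, $K_X+B$ is $\Q$-Cartier, and $\pi:(X',\Delta)\to(X,B)$ is the log canonical modification.} The next three statements are routine in the minimal model program. We include proofs in the form that we need.

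\begin{lem}
The exceptional locus of $\pi$ is a union of components of $\Delta$. There exist an ideal $\fa\subseteq\OO_X$ and a rational number $\lambda>0$ such that, for all divisors $E$ over $X$,
$$a(E;X',\Delta)=a(E;X,B)+\lambda v_E(\fa).$$
\end{lem}

\begin{proof}
Write $K_{X'}+\Delta=\pi^*(K_X+B)-\Theta$. Then $\Theta$ is exceptional and $-\Theta$ is $\pi$-ample, so $\Theta$ is effective by the negativity lemma [K-M, 3.39]. Every contracted curve has negative intersection with $\Theta$, and so $\supp\Theta$ is the whole exceptional locus. For a sufficiently divisible $r$, the ideal $\fa:=\pi_*\OO_{X'}(-r\Theta)$ generates $\OO_{X'}(-r\Theta)$. Take $\lambda=1/r$.
\end{proof}

If $X_0$ is normal, then $X$ is smooth at the codimension one points of $X_0$. If, in addition, no component of $B$ lies in $X_0$, then $B$ restricts to a divisor $B_0$, and $K_{X_0}+B_0=(K_X+B)_{|_{X_0}}$.

\begin{prop}
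Suppose that $X_0$ is normal and disjoint from $\Slc t$. Let $X'_0$ be the scheme $V(t\circ\pi)$. Then $B_0$ is defined and reduced, and $\pi_0:X'_0\to X_0$ is the log canonical modification of $(X_0,B_0)$, with boundary $\Delta_0:=\Delta_{|_{X'_0}}$.
\end{prop}

\begin{proof}
By hypothesis, $(X',\Delta+X'_0)$ is log canonical. Thus $X'_0$ contains no log canonical centre of $(X',\Delta)$ and, in particular, no component of $\Delta$. By 1.3, $\pi_0$ is birational. Also, the image of the exceptional locus of $\pi$ has codimension at least two in $X$ and has no component inside $X_0$. So $\pi$ is an isomorphism over every codimension one point of $X_0$.

We use the following depth theorem [K1, Theorem 7.20]. If $D$ is a $\Q$-Cartier Weil divisor on a log canonical pair, and $y$ is not the generic point of a log canonical centre, then $\operatorname{depth}_y\OO(D)\geqslant\min\{3,\operatorname{codim}y\}$. In our situation, it says that
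\begin{equation}
\OO_{X'}(D)_{|_{X'_0}}\text{ satisfies Serre's condition }S_2.\tag{$\dagger$}
\end{equation}
Taking $D=0$, we see that $X'_0$ is $S_2$. Off of $\Delta$, it is isomorphic to an open subset of $X_0$. It is also regular at its codimension one points on $\Delta$, because a singular point of a reduced boundary curve of a log canonical surface pair lies on no further boundary component [K1, Theorem 2.31]. Hence $X'_0$ is normal, and $X'$ is smooth at the codimension one points of $X'_0$.

Consequently, $\Delta_0$ is an integral divisor and $K_{X'_0}+\Delta_0=(K_{X'}+\Delta)_{|_{X'_0}}$ is $\pi_0$-ample. By adjunction, $(X'_0,\Delta_0)$ is log canonical, so $\Delta_0$ is reduced. It contains every $\pi_0$-exceptional divisor, by 1.3. At the other codimension one points of $X'_0$, it agrees with $B_0$, by the first paragraph.
\end{proof}

If $m\geqslant2$ and $m(K_X+B)$ is Cartier, let
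$$\mathcal Q_m(X,B):=\OO_X(m(K_X+B))\big/\pi_*\OO_{X'}(m(K_{X'}+\Delta)).$$
This sheaf is supported where $(X,B)$ is not log canonical. If the pair is log canonical on a punctured neighborhood of $x$, then the dimension of the stalk at $x$ is the \emph{log plurigenus} $\lambda_m(X,B,x)$. The \emph{volume} is the limit of $n!\,\lambda_m/m^n$ over sufficiently divisible $m$. For an isolated singularity and $B=0$, this is the volume of [BFF]; for a surface, it is Wahl's $-P\cdot P$.

\begin{prop}
Under the hypotheses of 1.4, $t$ is a non-zero-divisor on $\mathcal Q_m(X,B)$, and the cokernel of $t$ is $\mathcal Q_m(X_0,B_0)$. If $(X_0,B_0)$ is log canonical on a punctured neighborhood of $x$, then, for a small ball $\mathcal W$ around $x$ and all small $a$,
$$\lambda_m(X_0,B_0,x)=\sum_{y\in\mathcal W\cap X_a}\lambda_m(X_a,B_a,y).$$
The same formula holds for the volumes.
\end{prop}

\begin{proof}
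Let $\mathcal F:=\OO_{X'}(m(K_{X'}+\Delta))$. By $(\dagger)$, $\mathcal F/t\mathcal F$ is $S_2$. It therefore equals $\mathcal F_0:=\OO_{X'_0}(m(K_{X'_0}+\Delta_0))$, since the two agree in codimension one.

If $D$ is a $\Q$-Cartier Weil divisor on a log canonical pair $(X',\Delta)$ and $D-(K_{X'}+\Delta)$ is $\pi$-ample, then $R^i\pi_*\OO(D)=0$ for $i>0$ [F, Theorem 5.6.4]. As $m\geqslant2$, we get $R^1\pi_*\mathcal F=0$. Hence $\pi_*\mathcal F/t\,\pi_*\mathcal F=\pi_{0*}\mathcal F_0$, and this sheaf injects into $\OO_{X_0}(m(K_{X_0}+B_0))$. The first claim follows from the snake lemma.

By Bertini's theorem, the hypotheses of 1.4 hold for all but finitely many fibres. In the situation of the second claim, $\mathcal Q_m(X,B)$ is finite and flat over a small disk near $x$, so the length of its fibres is constant.
\end{proof}

\begin{exmp}
If $X$ is smooth and $B=0$, then $\Slc t$ is the set of points where the log canonical threshold of the fibre is less than $1$. A Morse point in dimension at least two is not in this set. Thus the inclusion in Theorem 0.2 can be proper.

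In the family $X=V(z^5+ty^6z+y^7x+x^{15})$ of Brian\c con and Speder, the origin is a critical point of $t$ for the canonical Whitney stratification, but it is not in $\overline{\Sigma_\C t}$ [M, Example 1.8]. So Theorem 0.2 applies to families which are not Whitney equisingular.

The word ``Cartier'' in Theorem 0.2 cannot be replaced by ``$\Q$-Cartier''. There are weighted homogeneous surface singularities $X_0$ which are not log canonical and which have a smoothing with $\Q$-acyclic Milnor fibre. Wahl [W2] showed that the total space $X$ can be chosen to be log terminal. Then $X'=X$ and $\Sigma_\C t$ is empty near the singular point, but that point lies in $\Slc t$.
\end{exmp}

\section*{Section 2. THE LINK BETWEEN DIFFERENTIAL FORMS AND CHARACTERISTIC CYCLES}
\setcounter{section}{2}\setcounter{thm}{0}

We return to a general $X$ and $B$. Let $c:=N-n$, and let $\omega_X:=\mathcal Ext^c(\OO_X,\omega_\U)$ be the dualizing sheaf. If $X$ is normal, this is $\OO_X(K_X)$. Let $\D$ be the Weyl algebra of $\U$, with its order filtration $F_\bullet\D$. We use right $\D$-modules, and refer to [HTT] for their general theory.

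For a closed set $S$ with $B\subseteq S\subseteq X$, consider the $\D$-module
$$M_S:=\Gamma\big(\U-S,\ \mathcal H^c_X(\omega_\U)\big).$$
The natural map from $\mathcal Ext$ to local cohomology sends a section $\omega\in\Gamma(X-B,\omega_X)$ to an element of $M_S$, which we also call $\omega$.

\begin{lem}
The characteristic variety of the submodule $\omega\D\subseteq M_S$ is contained in $|\Ch(\Pd)|$.
\end{lem}

\begin{proof}
Let $J:\U-B\to\U$ be the inclusion. The complex $RJ_*J^*R\Gamma_X(\omega_\U)[c]$ is regular holonomic. Its de Rham complex is the Verdier dual of $j_!\C^\bullet_{X-B}[n]$. Since local cohomology along $X$ vanishes below degree $c$, the degree zero cohomology of this complex is $J_*J^*\mathcal H^c_X(\omega_\U)$, whose module of sections is $M_B$. Under the Riemann--Hilbert correspondence, $M_B$ therefore corresponds to the dual of $\Pd$, and its characteristic variety is $|\Ch(\Pd)|$. Finally, $\omega\D\subseteq M_S$ is a quotient of $\omega\D\subseteq M_B$.
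\end{proof}

For the rest of this section, $S$ is nowhere dense and contains both $B$ and the singular set of $X$. We fix a projective morphism $\rho:Y\to X$ such that $Y$ is smooth, $\rho$ is an isomorphism over $X-S$, and $G:=\rho^{-1}(S)$ is a simple normal crossing divisor, with its reduced structure. We also write $z_i$ for $z_i\circ\rho$.

\begin{defn}
An effective integral divisor $L$ on $Y$ is \emph{admissible} if $L=\lfloor -A\rfloor$ for a $\rho$-ample $\Q$-divisor $A$ which is supported on $G$.
\end{defn}

For any effective divisor $L$ supported on $G$, let $C_L^\bullet$ be the complex of right $\D$-modules with terms
$$C_L^p:=\Omega_Y^{n+p}(\log G)(L)\otimes_{\C[z]}\D\qquad(-n\leqslant p\leqslant0)$$
and with differential
$$\nabla(\alpha\otimes P)=d\alpha\otimes P+\sum_i(dz_i\wedge\alpha)\otimes\partial_iP.$$

\begin{lem}
Restriction to $Y-G$ gives an isomorphism $\HH^0(Y,C_L^\bullet)\cong M_S$. It takes the class of $\omega\otimes1$ to $\omega$, whenever $\omega\in\Gamma(X-B,\omega_X)$ pulls back to a section of $\Omega^n_Y(\log G)(L)$.
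\end{lem}

\begin{proof}
Let $G_1$ be a component of $G$, with coefficient $l\geqslant0$ in $L$. We claim that $C^\bullet_{L+G_1}/C^\bullet_L$ is acyclic. Choose local coordinates $y_1,\dots,y_n$ adapted to $G$, with $G_1=V(y_1)$, and let $\iota$ be contraction with $v:=y_1\partial/\partial y_1$. Then
$$(\nabla\iota+\iota\nabla)(\alpha\otimes P)=\operatorname{Lie}_v(\alpha)\otimes P+\sum_iv(z_i)\,\alpha\otimes\partial_iP .$$
Each $v(z_i)$ is divisible by $y_1$. Thus, on the quotient complex, this operator is multiplication by $-(l+1)$, which is not zero. This proves the claim.

We may therefore pass to the direct limit over $L$ without changing the hypercohomology. As the inclusion $Y-G\to Y$ is affine, we obtain $\HH^0(Y,C_L^\bullet)=\HH^0(Y-G,C_L^\bullet)$. Now $Y-G=X-S$ is smooth and closed in $\U-S$. On it, $C^\bullet_L$ is the usual complex which computes the $\D$-module direct image of $\omega_{X-S}$. This direct image is $\mathcal H^c_X(\omega_\U)$, placed in degree zero. With a suitable sign, the standard identification takes $\omega\otimes1$ to $\omega$.
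\end{proof}

Filter $C^\bullet_L$ by $F_kC_L^p:=\Omega_Y^{n+p}(\log G)(L)\otimes F_{k+p}\D$. Then $F_kC^\bullet_L=0$ for $k<0$, and $F_0C_L^\bullet$ is the sheaf $\Omega^n_Y(\log G)(L)$ in degree zero. Let $\xi_i$ be the symbol of $\partial_i$, so that $R:=\C[z,\xi]$ is the coordinate ring of $T^*\U$. The associated graded complex is the Koszul complex
$$K^\bullet:=\Big(\Omega_Y^{n+\bullet}(\log G)(L)\otimes\C[\xi],\ \ \theta\wedge\Big),\qquad\theta:=\sum_i\xi_i\,dz_i .$$
We regard $K^\bullet$ as a complex of vector bundles on $Y\times\C^N$, and $\theta$ as a section of the pull-back of $\Omega^1_Y(\log G)$.

\begin{lem}
The $R$-modules $\HH^k(K^\bullet)$ are finitely generated. If $L$ is admissible, then $\HH^k(K^\bullet)=0$ for $k<0$.
\end{lem}

\begin{proof}
The map $\hat\rho:=\rho\times\operatorname{id}:Y\times\C^N\to T^*\U$ is proper, which proves the first statement.

Let $\Lambda$ be the image under $\hat\rho$ of the zero set of $\theta$. We claim that $\dim\Lambda\leqslant N$. Partition $Y$ into finitely many smooth pieces $Y_\beta$, each of which lies in one stratum of the normal crossing stratification and maps submersively onto a smooth locally closed set $Z_\beta\subseteq\U$. If $\theta$ vanishes at $(y,\xi)$ with $y\in Y_\beta$, then $\rho^*\xi$ annihilates the tangent space of the stratum through $y$. Hence $(\rho(y),\xi)\in T^*_{Z_\beta}\U$, and the claim follows.

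Let $\mathbb D:=R\mathcal Hom(-,\omega_{T^*\U}[2N])$. By Grothendieck duality, $\mathbb D(R\hat\rho_*K^\bullet)=R\hat\rho_*K^\vee$. Here $K^\vee$ is again a Koszul complex of $\theta$, and it has the term
$$\Omega^q_Y(\log G)(-G-L)\otimes\C[\xi]\qquad\text{in degree }q-n-N.$$
It is exact where $\theta\neq0$, so the cohomology of $R\hat\rho_*K^\vee$ is supported on $\Lambda$.

We now use the logarithmic Akizuki--Nakano theorem for $\Q$-divisors, in the relative form given in [AMPW, Section 2.1]. If $A$ is a $\rho$-ample $\Q$-divisor whose fractional part is supported on $G$, then
$$R^i\rho_*\big(\Omega_Y^q(\log G)(\lceil A\rceil-G)\big)=0\qquad\text{for }i+q>n.$$
Since $L$ is admissible, $-L=\lceil A\rceil$ for such an $A$. It follows that $R\hat\rho_*K^\vee$ has cohomology only in degrees $\leqslant-N$.

Let $\mathcal S$ be its cohomology sheaf in degree $s\leqslant-N$. The support of $\mathcal S$ has codimension at least $N$, so $\mathcal Ext^i(\mathcal S,\omega_{T^*\U})=0$ for $i<N$. Thus $\mathbb D(\mathcal S[-s])$ has cohomology only in degrees $\geqslant-N-s\geqslant0$. The same is then true of $R\hat\rho_*K^\bullet=\mathbb D(R\hat\rho_*K^\vee)$.
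\end{proof}

The next theorem is the source of all of our later results.

\begin{thm}
Let $L$ be admissible, and suppose that $\omega\in\Gamma(X-B,\omega_X)$ pulls back to a section of the line bundle $\Omega^n_Y(\log G)(L)$. Let $y\in Y$ be a point at which this section does not vanish. If $\xi$ is a covector at $\rho(y)$ whose pull-back is zero in the fibre of $\Omega^1_Y(\log G)$ at $y$, then
$$(\rho(y),\xi)\in|\Ch(\Pd)|.$$
\end{thm}

\begin{proof}
Let $F_kM_S:=\HH^0(Y,F_kC_L^\bullet)$. There are exact sequences
$$\HH^{-1}(\Gr_kC^\bullet_L)\longrightarrow F_{k-1}M_S\longrightarrow F_kM_S\longrightarrow\HH^0(\Gr_kC_L^\bullet),$$
and the left-hand terms are zero by 2.4. By 2.3, the $F_kM_S$ therefore form an exhaustive filtration of $M_S$. This filtration is compatible with $F_\bullet\D$ and is zero for $k<0$, and $\Gr M_S$ is an $R$-submodule of $\HH^0(K^\bullet)$.

Give $\omega\D$ the induced filtration. Then $\Gr(\omega\D)$ is a submodule of $\HH^0(K^\bullet)$, so it is finitely generated. Hence the filtration is good, and the support of $\Gr(\omega\D)$ is the characteristic variety of $\omega\D$. As $\omega\in F_0M_S$, the module $\Gr(\omega\D)$ contains the class $[\omega]\in\HH^0(K^\bullet)$ of the section $\omega$ of $K^0$.

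By hypothesis, $\theta$ vanishes at $(y,\xi)$. Thus evaluation of $K^0$ at that point is a map of complexes from $K^\bullet$ to the skyscraper sheaf at $(y,\xi)$. It induces an $R$-linear map $\HH^0(K^\bullet)\to R/\mathfrak m$, where $\mathfrak m$ is the maximal ideal of $(\rho(y),\xi)$. This map is non-zero on $[\omega]$, because $\omega$ does not vanish at $y$. So the annihilator of $[\omega]$ is contained in $\mathfrak m$, and $(\rho(y),\xi)$ is in the support of $\Gr(\omega\D)$. Now apply 2.1.
\end{proof}

\begin{rem}
Massey observed that the critical locus of $t$ with intersection cohomology coefficients is contained in the image of the critical locus of $t\circ\rho$, for every resolution $\rho$ [M, Remark 3.8]. Theorem 2.5 goes in the opposite direction. By $(*)$, a logarithmic critical point of $t\circ\rho$ maps into $\overline{\Sigma_{\Pd}t}$, provided that $\omega$ generates $\Omega^n_Y(\log G)(L)$ there.
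\end{rem}

\section*{Section 3. VISIBLE STRATA}
\setcounter{section}{3}\setcounter{thm}{0}

We keep the notation of Section 2, but the resolution is no longer fixed.

\begin{defn}
An irreducible closed set $Z\subseteq X$ is \emph{$\Pd$-visible} if the closure of $T^*_{Z_{\mathrm{reg}}}\U$ is a component of $|\Ch(\Pd)|$.
\end{defn}

By $(*)$, a $\Pd$-visible set on which $t$ is constant is contained in $\overline{\Sigma_{\Pd}t}$.

\begin{thm}
Let $\omega\in\Gamma(X-B,\omega_X)$, let $\fa\subseteq\OO_X$ be an ideal, and let $\lambda\geqslant0$ be rational. Put
$$a(E):=a_\omega(E)+\lambda v_E(\fa),$$
and suppose that $a(E)\geqslant0$ for all divisors $E$ over $X$. Then the centre of every divisor $E$ with $a(E)<1$ is $\Pd$-visible.
\end{thm}

\begin{proof}
Fix $E$ with $a(E)<1$. It appears on the normalized blow-up of some ideal $\mathfrak b$. Let $S$ be the union of $B$, the singular set of $X$, $V(\fa)$, $V(\mathfrak b)$, and $c(E)$. By Hironaka's theorem, a sequence of blow-ups with centres over $S$ gives a map $\rho:Y\to X$, as in Section 2, on which $\fa$ and $\mathfrak b$ become invertible. Then $E$ is a component of $G$, and $\fa\OO_Y=\OO_Y(-H)$ for an effective divisor $H$ supported on $G$.

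The divisor $-H$ is $\rho$-nef. Since $\rho$ is a composition of blow-ups over $S$, there is an effective divisor $H'$, supported on $G$, such that $-H'$ is $\rho$-ample. For small rational $\epsilon>0$, the divisor $A:=-\lambda H-\epsilon H'$ is $\rho$-ample and $\lfloor-A\rfloor=\lfloor\lambda H\rfloor$. Thus $L:=\lfloor\lambda H\rfloor$ is admissible.

The form $\omega$ is regular on $Y-G$. Along a component $G_i$ of $G$, its order as a rational section of $\Omega^n_Y(\log G)(L)$ is
$$a_\omega(G_i)+\lfloor\lambda v_{G_i}(\fa)\rfloor=\lfloor a(G_i)\rfloor\geqslant0 .$$
So $\omega$ is a regular section, and it does not vanish at a general point $y$ of $E$.

Let $\xi$ be any covector which is conormal to $c(E)$ at $\rho(y)$. In local coordinates with $E=V(y_1)$, write
$$\rho^*\xi=b_1y_1\,\frac{dy_1}{y_1}+b_2\,dy_2+\dots+b_n\,dy_n .$$
Since $\rho^*\xi$ annihilates $T_yE$, the functions $b_2,\dots,b_n$ vanish at $y$. So does $b_1y_1$. Theorem 2.5 now gives $(\rho(y),\xi)\in|\Ch(\Pd)|$. These points are dense in the conormal variety of $c(E)$. That variety has dimension $N$, and so it is a component of $|\Ch(\Pd)|$.
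\end{proof}

Recall that the \emph{canonical modification} of a normal variety $X$ is the projective birational model which has canonical singularities and relatively ample canonical divisor; it exists by [BCHM].

\begin{cor}
Suppose that $X$ is normal, $B$ is a reduced divisor, and $K_X+B$ is Cartier.

\noindent{\rm i)} The image in $X$ of every log canonical centre of $(X',\Delta)$ is $\Pd$-visible. In particular, this applies to every component of $\Delta$.

\noindent{\rm ii)} If $B=0$, then the centre of every exceptional divisor of the canonical modification of $X$ is $\Pd$-visible.

\noindent{\rm iii)} If $B=0$, and $Z$ is one of the sets in {\rm i)} or {\rm ii)}, then the complex link $\mathbb L$ of $X$ along $Z$ has $\widetilde H^{\,n-\dim Z-1}(\mathbb L;\C)\neq0$.
\end{cor}

\begin{proof}
Shrinking $X$, let $\omega$ generate $\OO_X(K_X+B)$. With $\fa$ and $\lambda$ as in 1.3, we have $a(E)=a(E;X',\Delta)\geqslant0$. The log canonical centres are the images of the divisors for which this number is zero. So 3.2 gives i).

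Let $X^c$ be the canonical modification. As in 1.3, $K_{X^c}+\Theta$ is the pull-back of $K_X$, where $\Theta$ is effective, is supported on the whole exceptional locus, and is a positive rational multiple of the divisor of an ideal $\fa\subseteq\OO_X$. For small rational $\epsilon>0$, the pair $(X^c,\epsilon\Theta)$ is log terminal. Its log discrepancies are $a_\omega(E)+(1-\epsilon)v_E(\Theta)$, and they are less than $1$ on the components of $\Theta$. So 3.2 gives ii).

When $B=0$, the multiplicity of the conormal variety of $Z$ in $\Ch(\Pd)$ is, up to sign, the reduced Betti number $\tilde b_{n-\dim Z-1}(\mathbb L)$ [M, 3.3 and 3.4]. This gives iii).
\end{proof}

\section*{Section 4. CONTINUOUS FAMILIES}
\setcounter{section}{4}\setcounter{thm}{0}

In [M, Definition 5.1], the family obtained by restricting $\Pd$ to the fibres of $t$ is called \emph{continuous} at the value $0$ if $\phi_t\Pd=0$. For such a family, Corollary 3.3 already shows that no exceptional divisor of $\pi$ lies over $X_0$. To get more, we extract roots of $t$. We again allow $X$ and $B$ to be general.

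For $k\geqslant1$, let $\widetilde X:=V(\tau^k-t)\subseteq X\times\C$, let $p:\widetilde X\to X$ be the projection, and let $\widetilde B:=p^{-1}(B)$. The map $p$ is finite, flat, and generically \'etale, so $\widetilde X$ is reduced and of pure dimension $n$. Let $\widetilde{\mathbf P}^\bullet$ be the perverse sheaf which Definition 1.2 attaches to $(\widetilde X,\widetilde B)$.

\begin{lem}
If $\phi_t\Pd=0$, then $\phi_\tau\widetilde{\mathbf P}^\bullet=0$. If $\omega\in\Gamma(X-B,\omega_X)$, then $\tilde\omega:=\tau^{1-k}p^*\omega$ belongs to $\Gamma(\widetilde X-\widetilde B,\omega_{\widetilde X})$.
\end{lem}

\begin{proof}
Let $\mathbf F^\bullet:=j_!\C^\bullet_{X-B}[n]$, so that $\widetilde{\mathbf P}^\bullet=\pH(p^*\mathbf F^\bullet)$. The map $p$ identifies $V(\tau)$ with $V(t)$. Nearby cycles are defined by passing to the universal cover of a punctured disk, and this cover is the same for $t$ and for $\tau$. Hence $\phi_\tau p^*\mathbf F^\bullet\cong\phi_t\mathbf F^\bullet$. Shifting by $-1$ and applying $\pH$, we obtain $\phi_\tau\widetilde{\mathbf P}^\bullet\cong\phi_t\Pd$.

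The residue of $\omega\wedge d\tau/(\tau^k-t)$ along the Cartier divisor $\widetilde X$ is a section of $\omega_{\widetilde X}$ over $\widetilde X-\widetilde B$. It equals $\pm\tilde\omega/k$.
\end{proof}

The following theorem says that, in a continuous family, a bound on the poles of a form passes from the general fibre to the special fibre. It requires no hypothesis on the singularities of $X$.

\begin{thm}
Suppose that $\phi_t\Pd=0$. Let $\omega\in\Gamma(X-B,\omega_X)$, let $\fa$ be an ideal, let $\lambda\geqslant0$ be rational, and put $a(E):=a_\omega(E)+\lambda v_E(\fa)$. If $a(E)\geqslant0$ for all divisors $E$ over $X$ with $v_E(t)=0$, then
$$a(E)\geqslant v_E(t)\qquad\text{for all divisors $E$ over $X$.}$$
\end{thm}

\begin{proof}
We may assume that $X_0$ is not empty. Take a log resolution of $\omega$, $\fa$, and $t$. Let $\gamma$ be the minimum of $a(E)/v_E(t)$ over the finitely many prime divisors on it with $v_E(t)>0$, and let $E_0$ attain this minimum. By fact (a) of Section 1,
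$$a(E)-\gamma\,v_E(t)\geqslant0$$
for all divisors $E$ over $X$. We must show that $\gamma\geqslant1$.

Suppose that $\gamma<1$. Choose $k$ so large that $\nu:=k-1-k\gamma\geqslant0$, and form $\widetilde X$ and $\tilde\omega$. Let $r$ be a common denominator of $\lambda$ and $\nu$, and let $\tilde\fa:=\tau^{r\nu}\fa^{r\lambda}\OO_{\widetilde X}$. Let $\widetilde E$ be a divisor over $\widetilde X$, with $E$ and $e$ as in fact (b). Since $k\,v_{\widetilde E}(\tau)=e\,v_E(t)$, we have
$$a_{\tilde\omega}(\widetilde E)+\frac1r\,v_{\widetilde E}(\tilde\fa)\ =\ e\,a(E)+(1-k+\nu)\,v_{\widetilde E}(\tau)\ =\ e\big(a(E)-\gamma\,v_E(t)\big).$$
This number is always non-negative, and it is zero when $\widetilde E$ lies over $E_0$. By Theorem 3.2, the centre of such an $\widetilde E$ is $\widetilde{\mathbf P}^\bullet$-visible. But this centre is contained in $V(\tau)$. By $(*)$, it lies in the support of $\phi_\tau\widetilde{\mathbf P}^\bullet$, which contradicts 4.1.
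\end{proof}

\begin{thm}
Suppose that $X$ is normal, $B$ is a reduced divisor, and $K_X+B$ is Cartier. Then
$$\Slc t\ \subseteq\ \overline{\Sigma_{\Pd}t}.$$
\end{thm}

\begin{proof}
Let $x\notin\overline{\Sigma_{\Pd}t}$; we may assume that $t(x)=0$. Replace $X$ by an affine neighborhood of $x$ which misses $\overline{\Sigma_{\Pd}t}$ and on which $\OO_X(K_X+B)$ has a generator $\omega$. Then $\phi_t\Pd=0$. With $\fa$ and $\lambda$ as in 1.3, we have $a(E)=a(E;X',\Delta)\geqslant0$ for all $E$. By 4.2, $a(E;X',\Delta)\geqslant v_E(t)$ for all $E$. This says exactly that $(X',\Delta+\dv(t\circ\pi))$ is log canonical.
\end{proof}

Theorem 0.2 now follows from 4.3, $(**)$, 1.4, and 1.5, since the points at which the fibres of a flat map are normal form an open set.

\begin{rem}
One cannot replace $\Pd$ by the intersection cohomology complex in 4.2. Let $X:=V(y^2-x^3-t^2x^2)$, with $B$ empty and $\fa=\OO_X$. The normalization is the $(u,t)$-plane, where $x=u^2-t^2$ and $y=ux$. As $t$ is a submersion on this plane, the intersection cohomology complex has no vanishing cycles. The form
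$$\omega=\frac{dx\wedge dt}{y}=\frac{2\,du\wedge dt}{u^2-t^2}$$
has $a_\omega(E)\geqslant0$ for all $E$. However, the blow-up of the origin of the plane gives a divisor with $a_\omega(E)=0$ and $v_E(t)=1$.
\end{rem}

\section*{Section 5. CONSTANT MILNOR NUMBERS AND TOPOLOGICAL TRIVIALITY}
\setcounter{section}{5}\setcounter{thm}{0}

We now express the hypothesis of Theorem 4.3 in more familiar terms. Suppose that $x\in X_0$ and that $X_0$ is normal. We say that the family \emph{has a simultaneous log canonical modification at $x$} if $x\notin\Slc t$. In that case, the conclusions of Propositions 1.4 and 1.5 hold near $x$.

\begin{cor}
Suppose that $X_0$ has an isolated complete intersection singularity of dimension at least two at $x$. Suppose also that the sum of the Milnor numbers of the singular points of $X_a$ near $x$ is independent of $a$, for all small $a$. Then the family, with $B=0$, has a simultaneous log canonical modification at $x$. The corresponding sums of the log plurigenera $\lambda_m$, for $m\geqslant2$, and of the volumes are independent of $a$.
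\end{cor}

\begin{proof}
Near $x$, both $X$ and $X_0$ are normal local complete intersections. Thus $K_X$ is Cartier and $\Pd=\C_X^\bullet[n]$. The perverse sheaf $\phi_t[-1]\Pd$ is supported at $x$, so its rank is the absolute value of the reduced Euler characteristic of the Milnor fibre of $t$. Smoothing the singular points of this fibre yields the Milnor fibre of $(X_0,x)$. Hence the rank is $\mu(X_0,x)-\sum_y\mu(X_a,y)$, which is zero. Apply 4.3 and 1.5.
\end{proof}

For families of functions, we need a bound on $|\Ch(\Pd)|$.

\begin{lem}
Let $B=V(f)$, and let $\Qd:=\pH(\C^\bullet_X[n])$. Then $|\Ch(\Pd)|\subseteq|\Ch(\Qd)|\cup|\Ch(\psi_f\Qd)|$.
\end{lem}

\begin{proof}
As $j$ is affine, $j_!$ preserves perversity and commutes with $\pH$. So $\Pd=j_!j^*\Qd$. The kernel of $\Pd\to\Qd$ is $\pH(\Qd_{|_B}[-1])$. This is also the kernel of the canonical map $\psi_f[-1]\Qd\to\phi_f[-1]\Qd$.
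\end{proof}

The hypotheses on $f$ in the next corollary are those of [M, Theorem 0.2]. Only one Betti number is assumed to be constant.

\begin{cor}
Let $W$ be a normal variety of dimension $d\geqslant2$, with $K_W$ Cartier, and let $\mathbf 0\in W$. Let $f$ be a regular function on $X:=\C\times W$ which vanishes on $\C\times\{\mathbf 0\}$, and let $f_t:=f(t,\cdot)$. Suppose that $f_0\in\mathfrak m^2_{W,\mathbf 0}$, that $\mathbf 0$ is an isolated point of $\Sigma_\C f_0$, and that the reduced Betti number $\tilde b_{d-1}$ of the Milnor fibre of $f_a$ at $\mathbf 0$ is independent of $a$, for all small $a$.

Then the pairs $(W,V(f_a))$ have a simultaneous log canonical modification at the origin.
\end{cor}

\begin{proof}
The divisor of $f_0$ is reduced near $\mathbf 0$, since the general points of a multiple component would lie in $\Sigma_\C f_0$. So, near the origin, $B:=\dv f$ is reduced and $K_X+B$ is Cartier. Note also that $f\in\mathfrak m^2_{X,(0,\mathbf 0)}$.

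Let $\Qd$ be as in 5.2. As $t$ is a projection, $\phi_t\Qd=0$. By [M, 5.9 and 5.14], the Milnor number of $f_a$ at $\mathbf 0$, with coefficients in $\Qd_{|_{X_a}}[-1]$, is the given Betti number, and it is not zero. Under these conditions, [M, Theorem 5.10] asserts that $\phi_t\psi_f\Qd=0$ near the origin. Thus, at the origin, $dt$ lies in neither $|\Ch(\Qd)|$ nor $|\Ch(\psi_f\Qd)|$. Apply 5.2, $(*)$, and 4.3.
\end{proof}

In the last two corollaries, the singularities may be non-isolated.

\begin{cor}
Let $f(t,z)$ be a reduced polynomial on $X:=\C\times\C^d$ which vanishes on $\C\times\{\mathbf 0\}$. Suppose that the pair $(X-V(f),\ \C\times\{\mathbf 0\})$ satisfies Thom's $a_f$ condition at the origin. Then the pairs $(\C^d,V(f_a))$ have a simultaneous log canonical modification at the origin.
\end{cor}

\begin{proof}
Here $|\Ch(\Qd)|$ is the zero section. By the theorem of Brian\c con, Maisonobe, and Merle recalled in [M, 2.3], $|\Ch(\psi_f\Qd)|$ consists of the limits, over $V(f)$, of covectors which are conormal to the non-zero levels of $f$. At the origin, all of these limits annihilate the $t$-axis, so $dt$ is not among them. Apply 5.2, $(*)$, and 4.3.
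\end{proof}

\begin{cor}
Let $X$ and $X_0$ be normal, and let $B$ be a reduced divisor such that $K_X+B$ is $\Q$-Cartier. Suppose that a neighborhood of $x\in X_0$ is homeomorphic to the product of a space $\mathcal W_0$ and a disk, in such a way that $t$ becomes the projection and $B$ becomes a product. If $K_X+B$ is not Cartier, suppose that the singular set of $X$ also becomes a product.

Then the family has a simultaneous log canonical modification at $x$.
\end{cor}

\begin{proof}
A sheaf which is pulled back from $\mathcal W_0$ has no vanishing cycles along $t$. If $K_X+B$ is Cartier, apply this to $j_!\C_{X-B}$ and use 4.3.

In general, shrink $X$ and let $q:\widehat X\to X$ be the index one cover for $K_X+B$, with $\widehat B:=q^{-1}(B)$. Then $\widehat X$ is normal, $q$ is finite and \'etale over $X_{\mathrm{reg}}$, and $K_{\widehat X}+\widehat B=q^*(K_X+B)$ is Cartier. Since $\widehat X$ is normal, $q_*\C_{\widehat X}$ is the underived direct image of a local system on $X_{\mathrm{reg}}$. Near $x$, the set $X_{\mathrm{reg}}$ is a product with a disk. Hence this local system, its direct image, and the sheaf $j_!j^*q_*\C_{\widehat X}$ are all pulled back from the first factor.

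As $q$ is finite, it follows that the perverse sheaf attached to $(\widehat X,\widehat B)$ has no vanishing cycles along $t\circ q$ near $q^{-1}(x)$. Shrink $X$ again, and apply 4.2 on $\widehat X$ to a generator of $\OO_{\widehat X}(K_{\widehat X}+\widehat B)$, with $\lambda$ and the pull-back of $\fa$ from 1.3. Under $q$, log discrepancies and orders of vanishing are both multiplied by the ramification index [K-M, 5.20]. So the hypothesis of 4.2 holds, and its conclusion gives $a(E;X',\Delta)\geqslant v_E(t)$ for all divisors $E$ over $X$.
\end{proof}

\section*{\S6. Concluding remarks}

Massey chose the $\C$-critical locus because it records changes in the topology of the fibres, and he showed that it governs Thom's condition. Theorem 0.2 shows that, on a normal Gorenstein space, it also governs the log canonical models of the fibres. Only the top perverse cohomology of the constant sheaf is needed for this.

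There are limits to what we have proved. Our spaces and functions are algebraic. We do not obtain a simultaneous resolution, and we learn nothing about a family whose fibres are already log canonical. Nor does the method address the constancy of the multiplicity in topologically trivial families of non-isolated hypersurface singularities. The obstruction in these last two problems is the same: Theorem 3.2 sees only those divisors along which some form has a pole. Reaching divisors of positive log discrepancy appears to require a different idea.

\end{document}
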